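\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\hL}{\widehat\Lambda}
\newcommand{\tV}{\widetilde V}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ad}{ad}
\newcommand{\head}[1]{\par\bigskip\noindent{\bf #1}\par\nopagebreak\medskip\noindent}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1}\ \slshape}{\par\medskip}
\newcommand{\pf}{\par\noindent{\bf Proof.}\ }
\newcommand{\qed}{\hfill{\bf q.e.d.}\par\medskip}

\begin{document}

\begin{center}
{\bf The integral Hodge structure, in every weight,\\
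of moduli spaces of sheaves on a K3 surface.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf Abstract.} Let $M$ be a smooth projective moduli space of stable sheaves
on a $K3$ surface, with Mukai vector $v$ and dimension greater than two. By
O'Grady and Yoshioka, $H^2(M;\ZZ)$ is the orthogonal complement of $v$ in the
Mukai lattice. We give a recipe of the same kind for every $H^{2k}(M;\ZZ)$,
including the Hodge structure, the intersection pairing and the cup product.
We do the same for the topological $K$-group with its Euler form. No prime is
inverted. We also show that the relations among the tautological generators
are obtained from the vanishing above the top degree by applying one explicit
operator and saturating.
\end{quote}

O'Grady [O] established Mukai's description of the second integral cohomology
of moduli spaces of sheaves on a $K3$ surface when the first Chern class is
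primitive. Yoshioka [Y] extended it to all primitive Mukai vectors, and Perego
and Rapagnetta [PR] to the singular spaces defined by a generic polarization.
These results concern weight two. In higher weight the rational theory is well
understood, but it does not distinguish Mukai vectors of the same square: the
corresponding smooth moduli spaces even have isomorphic homological motives
[MSY]. Over the integers, Markman found generators of the cohomology ring
[Ma1], showed that the ring and its Hodge structure depend only on the Mukai
lattice and the Mukai vector [Ma2], and identified the indecomposable quotients
in low degrees [Ma3]. For the Hilbert scheme there is an integral basis
[QW, LQ]. To our knowledge, no closed recipe comparable to $v^\perp$ was known
for the integral cohomology in all weights. This paper provides one.

\head{Statement of the results.}
Let $X$ be a compact complex manifold with no odd cohomology. We write
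$x\mapsto x^*$ for the involution equal to $(-1)^k$ on $H^{2k}(X)$, we put
$(x,y):=\int_X x^*y$, and we let $K(X)$ be the topological $K$-group. Let $S$
be a complex projective $K3$ surface and $\Lambda:=H^*(S;\ZZ)$. On $\Lambda$
the form $(\,,)$ is the {\it opposite} of Mukai's. Let $\eps\in H^0(S)$ be the
unit and $\omega\in H^4(S)$ the class of a point.

Fix a primitive Mukai vector $v$ with $(v,v)=2-2n$, $n\ge2$, and an ample
divisor for which every semistable sheaf with vector $v$ is stable. Let $M$ be
the moduli space, which we assume non-empty. It is smooth and projective of
dimension $2n$. There is a universal class $\cF\in K(S\times M)$, unique up to
a topological line bundle on $M$ [Ma1, \S3]. Let $\rho$ be the projection to
$M$. For $\gamma\in\Lambda$ let $[\gamma]\in K(S)$ be the class with Mukai
vector $\gamma$, and set
$$\cF_\gamma:=\rho_!(\cF^\vee\otimes[\gamma]),\qquad
\theta_k(\gamma):=\ch_k(\cF_\gamma)\in H^{2k}(M;\QQ).$$
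Thus $\theta_0(\gamma)=(v,\gamma)$, and $\theta_1|_{v^\perp}$ is Mukai's map.
For $w\in\Lambda_\QQ$ with $(v,w)=1$, the series
\begin{equation}
\theta^w(s,\gamma)=\sum_ks^k\theta^w_k(\gamma)
:=e^{-s\theta_1(w)}\sum_ks^k\theta_k(\gamma)\tag{1}
\end{equation}
does not depend on the choice of $\cF$.

Here is the recipe. Let $\hL:=\Lambda\oplus\ZZ\alpha\oplus\ZZ\beta$, where
$\alpha,\beta$ are isotropic and orthogonal to $\Lambda$, and
$(\alpha,\beta)=1$. For $\gamma\in\Lambda_\QQ$ define an isometry of $\hL_\QQ$ by
$$B_\gamma\alpha=\alpha+\gamma-\tfrac12(\gamma,\gamma)\beta,\qquad
B_\gamma x=x-(\gamma,x)\beta\quad(x\in\Lambda_\QQ),\qquad B_\gamma\beta=\beta.$$
Let $V$ be the polynomial $\QQ$-algebra in symbols $x(-k)$, $k>0$, linear in
$x\in\hL_\QQ$. Give $x(-k)$ {\it level} $k$. The {\it degree} of a monomial is
its level, plus the number of its factors $\beta(-k)$, minus the number of its
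factors $\alpha(-k)$. For $k>0$ let $x(k)$ be the derivation
$y(-l)\mapsto k\delta_{kl}(x,y)$, and let $x(0)$ be the scalar $(x,v)$. There is
a unique symmetric form on $V$ for which $(1,1)=1$ and $x(k)$ is adjoint to
multiplication by $x(-k)$. With dual bases $x_i,x^i$ of $\hL_\QQ$, put
$$L_m:=\frac12\sum_i\sum_{k\in\ZZ}:\!x_i(k)\,x^i(m-k)\!:\,,$$
where the colons mean that derivations are applied first. Let
$$P_v:=\{\xi\in V\text{ of level }n\mid L_m\xi=0\text{ for all }m>0\}$$
be the space of {\it physical states}, and let $\cP_v$ be its quotient by the
radical of the form. Regard $\hL$ as a Hodge structure of weight zero, with
$\alpha,\beta$ and the algebraic classes of type $(0,0)$. Then $\cP_v$ is a
Hodge structure of weight zero, graded by degree.

Next we define two lattices in $\cP_v$. Write
$$E_x(z)=\sum_kh_k(x)z^k:=\exp\sum_{k>0}x(-k)\frac{z^k}k.$$
Let $V_\ZZ\subset V$ be the subring generated by
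$$h_k(\gamma)\quad(\gamma\in\Lambda),\qquad \frac{\alpha(-k)^j}{j!},\qquad
\frac{\beta(-k)}k\qquad(j,k>0),$$
and let $V_K$ be the subring generated by the $h_k(x)$ with $x\in B_{v/2}\hL$.
We let
$$\mathbf H_v=\bigoplus_k\mathbf H_v^k\quad\text{and}\quad\mathbf K_v$$
be the images in $\cP_v$ of $P_v\cap V_\ZZ$ and of $P_v\cap V_K$. Here $k$ is
the degree.

Finally put $x(z):=\sum_kx(k)z^{-k-1}$ and
$\phi(z):=\sum_{k\ne0}\beta(k)z^{-k}/k$. For $\gamma\in\Lambda_\QQ$ set
\begin{equation}
\begin{gathered}
G(s,\gamma)=\sum_ks^kG_k(\gamma):=\Res_z\,\gamma(z)e^{s\phi(z)},\\
G^w(s,\gamma)=\sum_ks^kG^w_k(\gamma):=e^{-sG_1(w)}G(s,\gamma).
\end{gathered}\tag{2}
\end{equation}
The operators $G^w_k(\gamma)$ commute and act on $\cP_v$ (see I.1).

\begin{stmt}{(3) Main Theorem.}
There is a unique linear map $\Theta_v\colon\cP_v\to H^*(M;\QQ)$ such that
\begin{equation}
\Theta_v\bigl(\alpha(-1)^n/n!\bigr)=1,\qquad
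\Theta_v\bigl(G_k^w(\gamma)\xi\bigr)=\theta^w_k(\gamma)\cdot\Theta_v(\xi)\tag{4}
\end{equation}
for all $k,\gamma,w,\xi$. It is bijective and preserves the forms $(\,,)$.
Moreover:
\begin{enumerate}
\item For every $k$ it restricts to an isomorphism of integral Hodge structures
$$\mathbf H^k_v\ \cong\ H^{2k}(M;\ZZ)(k).$$
For $k=1$ we have $\mathbf H^1_v=v^\perp$, and the isomorphism is Mukai's map.
\item It maps $\mathbf K_v$ onto $\ch(K(M))\sqrt{\td M}$. Thus $K(M)$, with its
Euler form, is Hodge isometric to $\mathbf K_v$. The class of $\cO_M$
corresponds to $h_n(r_v)$, where
$$r_v:=B_{v/2}(\alpha+\beta)=\alpha+\frac v2+\frac{n+3}4\,\beta.$$
\end{enumerate}
\end{stmt}

The classes $\theta_k^w(\gamma)$ generate the rational cohomology ring, so (4)
determines the cup product. One can also eliminate $\alpha$ and $\beta$. For a
subspace $E\subset\hL_\QQ$ let $V(E)$ be the subalgebra generated by the
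$x(-k)$ with $x\in E$. Let $\ell_m$ be the operators on
$V(\Lambda):=V(\Lambda_\QQ)$ defined like the $L_m$, with dual bases of
$\Lambda_\QQ$. The kernel $\DD=\bigoplus\DD^d$ of $\ell_1$ is a subring, graded
by level. Put $\DD_\ZZ:=\DD\cap V_\ZZ$, and let
$\theta\colon V(\Lambda)\to H^*(M;\QQ)$ be the ring homomorphism
$\gamma(-k)\mapsto k!\,\theta_k(\gamma)$.

\begin{stmt}{(5) Theorem.}
Choose any $a\in\Lambda$ with $(a,v)=0$ and $(a,a)\neq0$. The operator
$$\mathsf f:=-a(1)+\sum_{k\ge1}\frac1k
\bigl(\ell_{1-k}\,a(k)-a(-k)\,\ell_{k+1}\bigr)$$
maps $\DD^{d+1}$ to $\DD^d$. For $0\le d\le2n$ the map $\theta$ induces an
isomorphism
$$\DD^d_\ZZ\big/\bigl(\DD^d_\ZZ\cap\mathsf f^{\,2n+1-d}\,\DD^{2n+1}\bigr)
\ \cong\ H^{2d}(M;\ZZ).$$
\end{stmt}

\noindent{\bf Comments.}
\begin{itemize}
\item The new content of the Main Theorem is integral. With rational
coefficients, a correspondence between $H^*(M)$ and string states was predicted
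by Harvey and Moore [HM]. For the Hilbert scheme it amounts to rewriting the
formulae of Nakajima, Grojnowski and Lehn [N, Gr, L] (see also [LQW, Ob1]) by
means of the no-ghost theorem of Goddard and Thorn [GT]. We prove the version
we need in I.3 and claim no novelty for it.
\item The integral form used for $V_K$, and the essence of Item~(3) of
Proposition~(I.1.4), are due to Borcherds [Bo], who also proved an integral
no-ghost theorem. The half-integral shift and the constant $(n+3)/4$ occur in
Beckmann's work [Be]. His $K3^{[n]}$ lattice is the orthogonal complement of $v$
in $B_{v/2}\hL$. The idea of deriving relations from the vanishing above the
top degree by an $\mathfrak{sl}_2$-action is Polishchuk's, for Jacobians [P].
Virasoro operators of central charge $24$ on the tautological classes appear
in [W].
\item The additive description holds for every manifold of $K3^{[n]}$-type
(II.3). We do not treat moduli spaces with strictly semistable sheaves. The
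passage from the Hilbert scheme to $M$ uses [Ma2], which relies on the
weight-two theorem, so we do not obtain an independent proof of that theorem.
\end{itemize}

\noindent{\bf Plan of the paper.}
Section~I treats the Hilbert scheme. In Section~II we deduce the Main Theorem
and give two corollaries. Theorem~(5) is proved in Section~III. The algebraic
results on $V$ used along the way are proved in the appendix.

\head{I. The case of the Hilbert scheme.}
For $n\ge0$ let $v_n:=\eps+(1-n)\omega$. The moduli space is $S^{[n]}$. We take
for $\cF$ the universal ideal sheaf, and we take $w=\omega$. Since
$\theta_1(\omega)=0$, we have $\theta^\omega_k=\theta_k$.

\begin{stmt}{(I.0.1) Theorem.}
For every $n\geq0$ there is a bijective degree-preserving isometry
$\Theta\colon\cP_{v_n}\to H^*(S^{[n]};\QQ)$ which satisfies (4) for $w=\omega$,
and such that
$$\Theta(\mathbf H_{v_n})=H^*(S^{[n]};\ZZ),\quad
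\Theta(\mathbf K_{v_n})=\ch(K(S^{[n]}))\sqrt{\td},\quad
\Theta(h_n(r_{v_n}))=\sqrt{\td}.$$
\end{stmt}

\head{I.1. Preliminaries.}
For $u\in\Lambda+\QQ\beta$ let $V_u$ denote $V$ with $x(0)=(x,u)$. We call $u$
the {\it momentum}. The $L_m$ satisfy the Virasoro relations with central charge
$26$, the adjoint of $L_m$ is $L_{-m}$, and $L_0$ is the level plus
$\frac12(u,u)$. So we may define $P_u$ and $\cP_u$ for all $u$ by the conditions
$L_0=1$ and $L_m=0$ $(m>0)$. An isometry $g$ of $\hL_\QQ$ induces an isometry
$V_u\to V_{gu}$ commuting with the $L_m$. Let $\fn$ be the span of the $L_{-m}$,
$m>0$. Then $\fn V_u$ is orthogonal to $P_u$.

The operator $L_{-1}$ is multiplication by $u(-1)$ plus the derivation
$x(-k)\mapsto kx(-k-1)$. For $k>0$ we have $y(k)E_x(z)=(x,y)z^kE_x(z)$. Hence,
for $m>0$,
\begin{equation}
L_mE_x(z)=\Bigl(z^{m+1}\partial_z+z^m\bigl[(x,u)+\tfrac{m-1}2(x,x)\bigr]\Bigr)
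E_x(z).\tag{I.1.1}
\end{equation}

We need the standard calculus of vertex operators [K, Ch.~5] only for $p$ in the
isotropic group $\ZZ\omega+\QQ\beta$. Let $e^p\colon V_u\to V_{u+p}$ be the
identity of $V$. For $x\in\hL_\QQ$ orthogonal to $p$ put
$$Y_p(z):=e^pz^{p(0)}\exp\Bigl(-\sum_{k\ne0}p(k)\frac{z^{-k}}k\Bigr),\qquad
A(x,p):=\Res_z\,x(z)Y_p(z).$$
This is the residue of a primary field of weight one, so it commutes with all
the $L_m$. Its adjoint is $A(x,-p)$. It therefore induces a map
$\cP_u\to\cP_{u+p}$. Since $\partial_zY_p=p(z)Y_p$, we have $A(p,p)=0$.

The commutator $[A(x,p),A(y,q)]$ is the residue of the field attached to the
vector $A(x,p)\,y(-1)e^q$. Since
$Y_p(z)\,y(-1)e^q=E_p(z)\bigl(y(-1)-(y,p)z^{-1}\bigr)e^{p+q}$, we get
\begin{equation}
[A(x,p),A(y,q)]=A\Bigl((x,q)y-(y,p)x+\bigl[(x,y)-(x,q)(y,p)\bigr]p,\ p+q\Bigr).
\tag{I.1.2}
\end{equation}

As an operator on $V$, $G(s,\gamma)$ is $A(\gamma,-s\beta)$. So by (I.1.2) the
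$G_k(\gamma)$ commute. The operator $G_k(\gamma)$ preserves the level and raises
the degree by $k$. Moreover $G_1(\gamma)$ is the derivation whose exponential is
induced by $B_\gamma$. As $B_{-sw}(v-s\beta)=v$, the composition
$$G^w(s,\gamma)=B_{-sw}\,A(\gamma,-s\beta)\colon\ V_v\to V_{v-s\beta}\to V_v$$
commutes with the $L_m$ and acts on $\cP_v$.

The next two propositions are proved in Section~IV. Put
$N:=H^2(S;\QQ)\oplus\QQ\alpha\oplus\QQ\beta$ and
$T_n:=P_{v_n}\cap V(N\oplus\QQ\omega)$. The {\it transverse part} of an element
of $T_n$ is obtained by setting all the $\omega(-k)$ equal to zero.

\begin{stmt}{(I.1.3) Proposition (Goddard--Thorn).}
Taking the transverse part is an isometry of $T_n$ onto the level $n$ part of
$V(N)$. The natural map $T_n\to\cP_{v_n}$ is an isomorphism.
\end{stmt}

\begin{stmt}{(I.1.4) Proposition.}
Let the momentum be $v\in\Lambda$, and let $\gamma,w\in\Lambda$ with $(v,w)=1$.
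\begin{enumerate}
\item The form takes integer values on $V_K$ and on $V_\ZZ$.
\item If $\xi\in V_K$ has level $n$, its component of lowest degree lies in
$V_\ZZ$.
\item The coefficients of $\exp\bigl(\sum_{j>0}G^w(j,\gamma)\,t^j/j\bigr)$
preserve $V_K$.
\end{enumerate}
\end{stmt}

We will also use the following known geometric results.

\begin{stmt}{(I.1.5) {\rm [N, Gr], [L, Th.~3.10]}.}
Let $q_m(a)$, for $m>0$ and $a\in H^*(S;\QQ)$, be Nakajima's operators on
$\mathbb H:=\bigoplus_nH^*(S^{[n]};\QQ)$. Let $q_{-m}(a)$ be $(-1)^m$ times the
Poincar\'e adjoint of $q_m(a)$, and let $q_0=0$. Let $\fd$ be multiplication by
$c_1(\cO^{[n]})=\theta_1(\eps)$. Then
$$[q_m(a),q_l(a')]=m\,\delta_{m+l,0}\int_Saa',\qquad
[[\fd,q_m(a)],q_l(a')]=-ml\,q_{m+l}(aa'),$$
and $\mathbb H$ is the irreducible Fock module generated by the vacuum
$1\in H^0(S^{[0]})$. If $a\in H^{2i}(S)$, then $q_m(a)$ maps $H^{2k}$ to
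$H^{2(k+m+i-1)}$.
\end{stmt}

\begin{stmt}{(I.1.6) {\rm [L], [EGL, \S2]}.}
The nested Hilbert scheme $Z=S^{[n,n+1]}$ is smooth. Let $\varphi,\psi,\tau$ be
its maps to $S^{[n]}$, $S^{[n+1]}$ and $S$. Then $\sigma:=(\varphi,\tau)$ is the
blow-up of the universal subscheme, with irreducible exceptional divisor
$\Delta$ (empty if $n=0$). We have $q_1(a)x=\psi_*(\tau^*a\cdot\varphi^*x)$. On
$S\times Z$ the quotient of the two universal ideal sheaves is the line bundle
$\cL:=\cO(-\Delta)$ on the graph of $\tau$.
\end{stmt}

\begin{stmt}{(I.1.7) {\rm [Ma1, Th.~1]}.}
The ring $H^*(M;\ZZ)$ is torsion-free, has no odd part, and is generated by the
Chern classes of the $\cF_\gamma$, $\gamma\in\Lambda$.
\end{stmt}

\noindent By [AH] it follows that $\ch$ is injective on $K(M)$, and that taking
leading terms identifies the associated graded group with $H^*(M;\ZZ)$. Hence,
by Poincar\'e duality, both $H^*(M;\ZZ)$ and $\ch(K(M))\sqrt{\td}$ are
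unimodular for $(\,,)$.

\head{I.2. Outline of the section.}
We first construct $\Theta$ over $\QQ$ and check (4). Then we show that the
visibly integral state $h_n(r_{v_n})$ is sent to $\sqrt{\td}$. By
Proposition~(I.1.4), multiplying by symmetric powers of the $\cF_\gamma$ keeps
us inside the lattice. So each geometric lattice is contained in its algebraic
counterpart. As in [O, I.6], a comparison of discriminants turns the inclusions
into equalities.

\head{I.3. The isomorphism over $\QQ$.}
Write $a=a_0\eps+a_1+a_2\omega$, with $a_0,a_2\in\QQ$ and $a_1\in H^2(S;\QQ)$.
For $m\ne0$ and $s\in\QQ$ define an operator $\cP_{v_n}\to\cP_{v_{n+m}}$ by
$$Q_m(a;s):=B_{-s\omega}\,A\Bigl(a_0(m\alpha-s\eps)-a_1+\frac{a_2}m\beta,\
-m\omega-s\beta\Bigr).$$
It is polynomial in $s$. Put $Q_m(a):=Q_m(a;0)$ and $Q_0:=0$.

\begin{stmt}{(I.3.1) Lemma.}
Let $m,l\ne0$, $m+l\neq0$ and $c=aa'$. Then
\begin{align*}
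[G^\omega(t,\gamma),Q_m(a;s)]&=-m\,Q_m\bigl(a\cdot
(\gamma_0\eps+t\gamma_1+t^2(\gamma_2-m^2\gamma_0)\omega);\,s+t\bigr),\\
[Q_m(a;s),Q_l(a')]&=ls\,Q_{m+l}\bigl(c-l^2s^2c_0\omega;\,s\bigr),\\
[Q_m(a;s),Q_{-m}(a')]&=m\,G^\omega\bigl(s,\
s^2c_0\eps+sc_1+(c_2-m^2s^2c_0)\omega\bigr).
\end{align*}
\end{stmt}

\pf By polynomiality we may assume $s,t\ne0$. If $0\ne p\in\ZZ\omega+\QQ\beta$
and $(x,p)=0$, then $B_{s\omega}x-x\in\QQ p$. So the operators $B_{s\omega}$
commute with all the $A(x,p)$ involved. It remains to apply (I.1.2) and to
reduce its first argument modulo $p+q$.

In the first case
$$(x,q)=-m\gamma_0,\qquad (y,p)=-tma_0,\qquad
(x,y)=\int\gamma_1a_1-sa_0\gamma_2,$$
and one substitutes $m\omega\equiv-(s+t)\beta$. In the other two cases, with
$l=-m$ in the last one,
$$(x,q)=lsa_0,\qquad(y,p)=-lsa'_0,\qquad
(x,y)=\frac mla_0a_2'+\frac lma_2a_0'-\int a_1a_1'.$$
The vector is then $ls(a_0y+a_0'x)+[(x,y)+l^2s^2c_0]p$. If $m+l\neq0$ one
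substitutes $p\equiv-ls\beta/(m+l)$. If $l=-m$ one substitutes $\beta\equiv0$
and $p\equiv-m\omega$.\qed

Setting $s=0$, we see that the $Q_m(a)$ satisfy the first relation of (I.1.5).
They preserve $\bigoplus T_n$, because $\omega(k)$ vanishes on
$V(N\oplus\QQ\omega)$ for $k>0$. On transverse parts $Q_m(a)$ acts as
\begin{equation}
\bigl(ma_0\alpha-a_1+a_2\beta/m\bigr)(-m).\tag{I.3.2}
\end{equation}
By (I.1.3), $\bigoplus_n\cP_{v_n}$ is therefore the Fock module generated by
$1\in\cP_{v_0}$. We define $\Theta\colon\bigoplus_n\cP_{v_n}\to\mathbb H$ to be
the isomorphism which matches the vacua and takes $Q_m(a)$ to $q_m(a)$.

\begin{stmt}{(I.3.3) Proposition.}
The map $\Theta$ is a degree-preserving isometry and satisfies (4) for
$w=\omega$.
\end{stmt}

\pf The operators $Q_m(a)$ and $q_m(a)$ shift degrees by the same amount. Their
adjoints for $(\,,)$ are $-Q_{-m}(a^*)$ and $-q_{-m}(a^*)$. This gives the first
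assertion. The element $\alpha(-1)^n$ lies in $T_n$, so by (I.3.2) it equals
$Q_1(\eps)^n1$. Its image is $q_1(\eps)^n1=n!$.

Now identify the two sides by $\Theta$, and let $D:=G_1^\omega(\eps)$. The first
formula of (I.3.1) gives
\begin{equation}
[D,Q_m(a;s)]=-m\,\partial_sQ_m(a;s).\tag{I.3.4}
\end{equation}
Differentiate the other two formulae at $s=0$. Since $G_0(c_1)=0$ and
$G^\omega_1(\omega)=0$, we obtain $[[D,q_m(a)],q_l(a')]=-ml\,q_{m+l}(aa')$ for
all $m,l$. By (I.1.5), $[D-\fd,q_m(a)]$ commutes with all the $q_l(a')$, so it
is a scalar. It changes $n$, so it is zero. Then $D-\fd$ is a scalar, and it
kills the vacuum. Hence $D=\fd$.

By (I.3.4) we have $Q_1(a;s)=e^{-s\ad\fd}q_1(a)$. Therefore
\begin{equation}
[G^\omega(s,\gamma),q_1(a)]=-e^{-s\ad\fd}\,q_1\bigl(a\cdot
(\gamma_0\eps+s\gamma_1+s^2(\gamma_2-\gamma_0)\omega)\bigr).\tag{I.3.5}
\end{equation}
On the other hand, (I.1.6) and the triviality of $K_S$ give
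$$\psi^*\cF_\gamma=\varphi^*\cF_\gamma-\cL^{-1}\otimes\tau^*[\gamma],\qquad
c_1(\cL)=\psi^*\fd-\varphi^*\fd.$$
As $\ch[\gamma]=\gamma-\gamma_0\omega$, multiplication by
$\theta^\omega(s,\gamma)$ also satisfies (I.3.5). Both operators commute with
$\fd$, and both act on the vacuum by $(v_0,\gamma)$. By (I.1.5), $\fd$ and the
$q_1(a)$ generate $\mathbb H$ from the vacuum. So the two operators are
equal.\qed

\head{I.4. The square root of the Todd class.}
The following identity links the integral structures on the two sides.

\begin{stmt}{(I.4.1) Proposition.}
The element $h_n(r_{v_n})$ belongs to $P_{v_n}$, and
$\Theta(h_n(r_{v_n}))=\sqrt{\td S^{[n]}}$.
\end{stmt}

\pf Write $v=v_n$ and $r=r_v$. Then $(r,r)=2$ and $(r,v)=1-n$. By (I.1.1),
$$L_mh_n(r)=\bigl[(n-m)+(1-n)+(m-1)\bigr]h_{n-m}(r)=0.$$
Put $y_n:=\Theta(h_n(r))$ and $t_n:=\sqrt{\td S^{[n]}}$, so that $y_0=t_0=1$. We
show that both sequences solve the recursion
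\begin{equation}
q_{-1}(a)\,e^{\pm\fd/2}x_{n+1}=-(a_0+a_2)\,e^{\pm\fd/2}x_n\tag{I.4.2}
\end{equation}
for all $a$ and both signs, and that the solution is unique. Note that
$(q_{-1}(a)x)^*=q_{-1}(a^*)x^*$. So one sign suffices if $x_n^*=x_n$ for all $n$.

\smallskip
{\it The classes $t_n$.} The odd Chern classes vanish, so $t_n^*=t_n$. The
variety $Z$ is a smooth Lagrangian subvariety of
$S^{[n]}\times S\times S^{[n+1]}$, for the difference of the symplectic forms;
this can be checked where the subschemes are reduced. Its normal bundle is thus
$\Omega_Z$, and the Todd class of the product restricts to
$\td(Z)^2e^{-c_1(Z)}$. By (I.1.6), $K_Z=\cO(\Delta)$, so
$c_1(Z)=\psi^*\fd-\varphi^*\fd$. Hence
$$\td Z=\psi^*\bigl(e^{\fd/2}t_{n+1}\bigr)\cdot
\sigma^*\bigl(e^{-\fd/2}t_n\otimes(\eps+\omega)\bigr).$$
Since $R\sigma_*\cO_Z=\cO$, Grothendieck--Riemann--Roch gives
$\sigma_*\td Z=t_n^2\otimes(\eps+\omega)^2$. Therefore
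$$\sigma_*\psi^*\bigl(e^{\fd/2}t_{n+1}\bigr)=e^{\fd/2}t_n\otimes(\eps+\omega).$$
This is (I.4.2) with the upper sign.

\smallskip
{\it The classes $y_n$.} The series $F(t):=E_r(t)E_{v-r}(t-z)$ satisfies
$L_{-1}F=\partial_tF$. Integrating from $0$ to $z$ gives
$$h_n(r)\equiv(-1)^nh_n(v-r)\pmod{L_{-1}V}.$$
The vector $v-r$ is obtained from $r$ by changing the signs of $\alpha$ and
$\beta$. So the right-hand side is obtained from $h_n(r)$ by multiplying the
degree $k$ component by $(-1)^k$. Hence $y_n^*=y_n$.

On $\cP_v$ the operator $\fd=D$ is $G_1(\delta)$, where
$\delta=\eps+(n-1)\omega$. So $e^{-\fd/2}$ is induced by $B_{-\delta/2}$, and
$$B_{-\delta/2}\,r=B_{(1-n)\omega}(\alpha+\beta)=\alpha+\beta+(1-n)\omega.$$
Thus $e^{-\fd/2}y_n$ comes from the element of $T_n$ with transverse part
$h_n(\alpha+\beta)$. By (I.3.2), $q_{-1}(a)$ acts on transverse parts as
$-(a_0\alpha+a_1+a_2\beta)(1)$. It sends $h_{n+1}(\alpha+\beta)$ to
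$-(a_0+a_2)h_n(\alpha+\beta)$. This is (I.4.2) with the lower sign.

\smallskip
{\it Uniqueness.} Suppose that $y_n=t_n$ and $x:=y_{n+1}-t_{n+1}\neq0$. Then
$q_{-1}(a)$ kills $\cosh(\fd/2)x$ and $\sinh(\fd/2)x$. Let $x'$ be the component
of $x$ of lowest degree. Taking $a$ homogeneous, we find
$q_{-1}(a)x'=q_{-1}(a)\fd x'=0$. So $x'$ is killed by all the $q_{-1}(a)$ and
$[\fd,q_{-1}(a)]$. By (I.1.5) it is then killed by all the $q_{-m}(a)$, $m>0$.
Only multiples of the vacuum have this property, and $n+1>0$. This is a
contradiction.\qed

\head{I.5. Proof of Theorem (I.0.1).}
It remains to identify the lattices. Write $v=v_n$. Let $\mathcal A$ be the ring
of operators generated by the coefficients of
$\exp\bigl(\sum_jG^\omega(j,\gamma)t^j/j\bigr)$, $\gamma\in\Lambda$. By (I.1.4)
it preserves $P_v\cap V_K$. The class $\theta^\omega(j,\gamma)$ is the Chern
character of the $j$-th Adams operation applied to $\cF_\gamma$. So by (I.3.3)
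the coefficient of $t^i$ corresponds to multiplication by
$\ch(\mathrm{Sym}^i\cF_\gamma)$.

The $k$-th $K$-theoretic Chern class of a virtual bundle (for a sum of line
bundles $\cL_i$, the $k$-th elementary symmetric function of the $\cL_i-1$) is
an integral polynomial in its symmetric powers. Its Chern character is $c_k$
plus terms of higher degree. This is a formal identity in the $\ch_j$, so it
applies to the commuting operators $G_j^\omega(\gamma)$.

Let $c$ be a monomial in the Chern classes of the $\cF_\gamma$. Let $C$ be the
operator obtained by writing $c$ in terms of the $\theta_j(\gamma)$ and
substituting the $G_j^\omega(\gamma)$. By the previous paragraph there are
$\kappa_c\in K(S^{[n]})$ and $A_c\in\mathcal A$ such that $A_c$ corresponds to
multiplication by $\ch\kappa_c$, and
$$\ch\kappa_c=c+(\text{higher degree}),\qquad A_c=C+(\text{higher degree}).$$
By (I.1.7) the monomials $c$ span $H^*(S^{[n]};\ZZ)$, and hence the $\kappa_c$
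span $K(S^{[n]})$.

Since $r_v\in B_{v/2}\hL$, the element $\xi_c:=A_c\,h_n(r_v)$ lies in
$P_v\cap V_K$. By (I.4.1), $\Theta(\xi_c)=\ch(\kappa_c)\sqrt{\td}$. The physical
state $C\,\alpha(-1)^n/n!$ is either zero or the component of $\xi_c$ of lowest
degree. So it lies in $V_\ZZ$ by (I.1.4), and its image under $\Theta$ is $c$.
We have shown that
$$H^*(S^{[n]};\ZZ)\subset\Theta(\mathbf H_v),\qquad
\ch(K(S^{[n]}))\sqrt{\td}\subset\Theta(\mathbf K_v).$$
In each inclusion the left-hand side is a unimodular lattice of full rank. By
(I.1.4) and (I.3.3) the form is integral on the right-hand side, which is
therefore contained in the dual of the left-hand side. So both inclusions are
equalities.\qed

\head{II. Proof of the main theorem.}
The lattice $\Lambda$ is even, unimodular and contains two orthogonal hyperbolic
planes. So it has an isometry $g$ with $gv_n=v$. We use the following result of
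Markman [Ma2, Ths.~1.2 and 3.10]; see also [Ob2, \S2] for this formulation.

\begin{stmt}{(II.1) Theorem (Markman).}
There is a graded ring isomorphism
$\Gamma\colon H^*(S^{[n]};\QQ)\to H^*(M;\QQ)$ which preserves integrals and the
Chern classes of the tangent bundles, and which satisfies
$\Gamma\,\theta^w_k(\gamma)=\theta_k^{gw}(g\gamma)$ for $w=v_n/(v_n,v_n)$.
\end{stmt}

If $(v,w)=(v,w')=1$, then (1) and (2) give
\begin{equation}
\theta^{w'}(s,\gamma)=e^{-s\theta_1^w(w')}\theta^w(s,\gamma),\qquad
G^{w'}(s,\gamma)=e^{-sG_1^w(w')}G^w(s,\gamma).\tag{II.2}
\end{equation}
So (4) and the formula in (II.1) hold for every $w$ once they hold for one.

Twist the universal class on $S\times M$ by a line bundle so that
$\theta_1(g\omega)=0$. This is possible because $\cF_{g\omega}$ has rank one.
Then $\Gamma\ch(\cF_\gamma)=\ch(\cF_{g\gamma})$. On both varieties the Chern
classes of the $\cF_\gamma$ generate the integral cohomology, and their
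symmetric powers generate the $K$-ring, as in I.5. Hence $\Gamma$ identifies the
integral cohomology rings, and also the lattices $\ch(K)\sqrt{\td}$.

Extend $g$ to $\hL$ by fixing $\alpha$ and $\beta$. It carries
$\cP_{v_n}$, $\mathbf H_{v_n}$, $\mathbf K_{v_n}$, $r_{v_n}$ and the operators
(2) to the corresponding objects for $v$. By Theorem~(I.0.1), the map
$\Theta_v:=\Gamma\circ\Theta\circ g^{-1}$ is a bijective degree-preserving
isometry. It satisfies (4), identifies both pairs of lattices, and sends
$h_n(r_v)$ to $\sqrt{\td M}$.

By (I.1.7) and (4), the space $\cP_v$ is spanned by the images of the
multilinear maps
$$(\gamma_1,\dots,\gamma_j)\mapsto
G^w_{k_1}(\gamma_1)\cdots G^w_{k_j}(\gamma_j)\,\alpha(-1)^n/n!.$$
This proves uniqueness. Now take $w=v/(v,v)$. These maps are then equivariant
for the real isometries of $\Lambda$ fixing $v$, so they are morphisms of Hodge
structures. The maps $\theta^w_k\colon\Lambda_\QQ\to H^{2k}(M;\QQ)(k)$ are also
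morphisms of Hodge structures. Indeed, on a projective bundle over $M$ there is
an algebraic universal sheaf, which differs from $\cF$ by a topological line
bundle, and (1) is insensitive to this twist. By (4), $\Theta_v$ is a morphism of
Hodge structures.

Finally we compute $\mathbf H_v^1$. Write $\alpha^{(i)}:=\alpha(-1)^i/i!$. The
elements of $V_\ZZ$ of level $n$ and degree one are
$$\xi=\gamma(-1)\alpha^{(n-1)}+j\,\alpha(-2)\alpha^{(n-2)},\qquad
\gamma\in\Lambda,\ j\in\ZZ.$$
Such an element is physical if and only if $(\gamma,v)=j(v,v)$. In that case
$\gamma':=\gamma-jv$ lies in $v^\perp$, and
$$\xi-jL_{-1}\alpha^{(n-1)}=\gamma'(-1)\alpha^{(n-1)}=G_1^w(\gamma')\alpha^{(n)}.$$
Pairing with the physical states $\gamma''(-1)\beta(-1)^{n-1}$, for
$\gamma''\in v^\perp$, shows that the class of $\xi$ determines $\gamma'$. Thus
$\mathbf H^1_v=v^\perp$, and by (4) the map $\Theta_v$ restricts to $\theta_1$.
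This completes the proof of the Main Theorem.\qed

\begin{stmt}{(II.3) Corollary.}
Let $X$ be a compact hyperk\"ahler manifold of $K3^{[n]}$-type, $n\geq2$.
Identify $H^*(X)$ with $H^*(S^{[n]})$ by a parallel transport. Give $\Lambda$
the Hodge structure for which $v=v_n$ has type $(0,0)$ and
$v^\perp=H^2(X;\ZZ)(1)$. Then $\Theta$ induces Hodge isomorphisms
$\mathbf H^k_v\cong H^{2k}(X;\ZZ)(k)$ for all $k$, and a Hodge isometry
$\mathbf K_v\cong K(X)$.
\end{stmt}

\pf Parallel transport preserves the two lattices and the form, so only the
Hodge structures have to be compared. The Lie algebra
$\mathfrak{so}(v_\QQ^\perp\oplus\QQ\alpha\oplus\QQ\beta)$ acts on $\cP_v$. It is
generated by the $\mathfrak{sl}_2$-triples containing the grading operator and
$G_1(\gamma)$, for $\gamma\in v^\perp$ non-isotropic. By (4) these are the
Lefschetz triples. So $\Theta$ identifies this action with that of the
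Looijenga--Lunts--Verbitsky algebra. The operator equal to $i(p-q)$ on
$H^{p,q}(X)$ lies in the subalgebra $\mathfrak{so}(v^\perp_{\mathbf R})$
[LL, \S4]. It is therefore determined by its action on $H^2(X)$.\qed

Moduli spaces of the same dimension on $S$ need not have Hodge isometric second
cohomology. The next corollary shows that their $K$-groups often agree
nevertheless. Its hypothesis holds for every fine moduli space.

\begin{stmt}{(II.4) Corollary.}
Let $d$ be the greatest common divisor of the numbers $(v,\gamma)$, for
$\gamma\in\Lambda$ algebraic. If $\gcd(d,n-1)=1$, then $K(M)$ and $K(S^{[n]})$
are Hodge isometric.
\end{stmt}

\pf By construction $\mathbf K_v$ depends only on the pair $(B_{v/2}\hL,v)$, up
to Hodge isometry. The map $B_{-v/2}$ identifies this pair with
$(\hL,v+(1-n)\beta)$. The algebraic part of $\hL$ contains two orthogonal
hyperbolic planes. In it, the vectors $v+(1-n)\beta$ and $v_n+(1-n)\beta$ have
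the same square, and both have divisibility one. By Eichler's criterion
[GHS, Prop.~3.3] one is sent to the other by an isometry acting trivially on the
discriminant group. Extend this isometry by the identity of the transcendental
lattice, and apply Item~(2) of the Main Theorem.\qed

\head{III. Generators and relations.}
In this section we prove Theorem~(5). The momentum is $v$ throughout.

The operator $\ell_1$ is the derivation $\gamma(-k)\mapsto k\gamma(1-k)$. Choose
$w\in\Lambda$ with $(v,w)=1$, and put
$$\gamma^w(-k):=\sum_{j=0}^k\binom kj(-w(-1))^j\,\gamma(j-k).$$
These elements are killed by $\ell_1$. Together with $w(-1)$ they generate
$V(\Lambda)$, and $\ell_1w(-1)=1$. Hence they generate $\DD$. We have
$\theta(\gamma^w(-k))=k!\,\theta^w_k(\gamma)$, so $\theta|_\DD$ does not depend
on $\cF$, and we may assume $\theta_1(w)=0$. For $\gamma\in\Lambda$ the series
$$\exp\sum_k\gamma^w(-k)\frac{z^k}k=
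(1+w(-1)z)^{-(\gamma,v)}E_\gamma\Bigl(\frac z{1+w(-1)z}\Bigr)$$
has coefficients in $\DD_\ZZ$. Their images are the classes
$\theta(h_k(\gamma))=(-1)^kc_k(-\cF_\gamma)$. By (I.1.7) we get
$\theta(\DD_\ZZ)=H^*(M;\ZZ)$. It remains to find the kernel of $\theta|_\DD$
over $\QQ$.

We work with the graded dual of $\DD$, which is
$\cN:=V(\Lambda)/\ell_{-1}V(\Lambda)$. The idea is that $\cN$ is the space of
physical states of a localization of $V$. Put
$$b:=\beta(-1),\quad y_m:=\frac{\beta(-m-1)}b,\quad \tV:=V[b^{-1}],\quad
\tV':=V(\Lambda)[b^{\pm1},y_1,y_2,\dots].$$
The $x(k)$ and the $L_m$ act on $\tV$. For $m\ge-1$, $L_m$ acts on $\tV'$ as
$\ell_m$ plus a derivation in the $\beta$'s. For $m>0$ this derivation kills $b$
and sends $y_m$ to $m+1$. By Lemma~(IV.2),
$\tV/\fn\tV=\tV'/L_{-1}\tV'$. The substitution $b=1$, $y_m=0$ takes $L_{-1}$ to
$\ell_{-1}$, so it defines a map
$$\pi\colon\tV/\fn\tV\to\cN.$$

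Let $W$ be $V$ or $\tV$. Let $\cZ(W)\subset W/\fn W$ consist of the classes of
those $\xi$ of level $n$ for which $L_1\xi$ and $(L_2+\frac32L_1^2)\xi$ lie in
$\fn W$. By (IV.3) this condition depends only on the class of $\xi$. By (IV.4),
$\cZ(V)=\cP_v$.

\begin{stmt}{(III.1) Lemma.}
For $F\in\DD$ and $\xi\in\tV$ put $\lambda_F(\xi):=(\pi\xi,F)$. Then
$\lambda_F(b\xi)=\lambda_F(\xi)$ and $\lambda_F(y_m\xi)=0$. If $\xi\in P_v$,
then $\lambda_F(\xi)=(\Theta_v\xi,\theta F)$. In particular $\pi(\cP_v)$ is the
annihilator of $\ker\theta|_\DD$.
\end{stmt}

\pf Let $\widehat F$ be the operator obtained from $F$ by substituting
$k!\,G_k(\gamma)$ for $\gamma(-k)$. It is a polynomial in the $G^w_k(\gamma)$,
so it commutes with the $L_m$ and with the $\beta(k)$. Define
$\lambda(\xi):=(\xi,\widehat Fe^{\alpha(-1)})$ for $\xi\in V$. For $m,k>0$ the
series $e^{\alpha(-1)}$ is killed by $L_m$ and by $\beta(k)-\delta_{k1}$. Hence
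$\lambda$ kills $\fn V$, and $\lambda(\beta(-k)\xi)=\delta_{k1}\lambda(\xi)$.
Extend $\lambda$ to $\tV$ by $\lambda(b^{-j}\xi):=\lambda(\xi)$. The extension
kills $\fn\tV$, because $[L_{-m},b]=\beta(-m-1)$.

Modulo the $\beta(-k)$, the field $\phi(z)$ acts on $V(\Lambda)e^{\alpha(-1)}$
as $z^{-1}$. So $k!\,G_k(\gamma)$ acts as $\gamma(-k)$, and
$\lambda(\xi)=(\xi,F)$ for $\xi\in V(\Lambda)$. Therefore $\lambda=\lambda_F$.
The formula on $P_v$ now follows from (4).\qed

\begin{stmt}{(III.2) Proposition.}
The map $\pi\colon\cZ(\tV)\to\cN$ is an isomorphism.
\end{stmt}

\pf Let $x\in V(\Lambda)$ have level $d$. By Lemma~(IV.1) it has a unique lift to
$V(\Lambda)[y_1,y_2,\dots]$ killed by all $L_m$, $m>0$. Multiplying this lift by
$b^{n-d}$ gives an element of level $n$ with the same property, namely
\begin{equation}
\widetilde x=b^{n-d}\Bigl(x-\sum_{m\ge1}\frac{y_m\,\ell_mx}{m+1}
+(\text{order}\ge2\text{ in the }y\text{'s})\Bigr).\tag{III.3}
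\end{equation}
The linear term is forced by $L_m\widetilde x=0$. As $\pi\widetilde x$ is the
class of $x$, the map is surjective.

For injectivity, filter $\tV'$ by the number of factors $\gamma(-k)$ with
$\gamma\in\Lambda_\QQ$, which we call the length. The leading part of $L_{-1}$,
and of $\ell_{-1}$, is multiplication by $v(-1)$. So the longest component of an
element of their images is divisible by $v(-1)$. For $m>0$, $L_m$ does not raise
the length. Its leading part $\bar L_m$ is a derivation killing $v(-1)$.

Let $\xi\in\tV'$, of level $n$, represent a non-zero class of $\cZ(\tV)$ killed
by $\pi$, and choose $\xi$ of minimal length. By minimality its longest
component $\bar\xi$ is not divisible by $v(-1)$. Modulo $v(-1)$, the element
$\bar\xi$ is killed by $\bar L_1$ and $\bar L_2$, hence by all the $\bar L_m$.
Modulo $v(-1)$ it also vanishes at $b=1$, $y=0$. Write
$\bar\xi=\sum b^{n-d}\xi_d$, with $\xi_d\in V(\Lambda)[y_1,y_2,\dots]$ of level
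$d$. Each $\xi_d$ has the same two properties. Lemma~(IV.1), applied to
$V(\Lambda)/(v(-1))$, shows that each $\xi_d$ is divisible by $v(-1)$. This is a
contradiction.\qed

Let $f$ be the derivation of $\tV$ induced by the infinitesimal isometry
$x\mapsto(\alpha,x)a-(a,x)\alpha$. This isometry kills $v$, so $f$ commutes with
the $L_m$. Thus $f$ acts on $\cZ(V)$ and on $\cZ(\tV)$.

\begin{stmt}{(III.4) Proposition.}
The map $\cZ(V)\to\cZ(\tV)$ is injective. Its image consists of the elements
killed by a power of $f$.
\end{stmt}

\pf Let $E:=a^\perp\subset\Lambda_\QQ$ and $W:=V(\QQ a+\QQ\alpha+\QQ\beta)$. Then
$V=V(E)\otimes W$ and $\tV=V(E)\otimes W[b^{-1}]$ as $\fn$-modules, and $f$ acts
only on the second factor. The space $E$ is indefinite of rank $23$, so it is
spanned by isotropic vectors. In particular it contains an isotropic $\omega'$
with $(\omega',v)=1$. By (IV.2), $V(E)=U(\fn)\otimes C$ for a subspace $C$.
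Consequently
$$V/\fn V=C\otimes W\ \subset\ C\otimes W[b^{-1}]=\tV/\fn\tV.$$
This proves injectivity, and shows that $\cZ(V)=\cZ(\tV)\cap(V/\fn V)$.

If $\eta\in W$ is not divisible by $b$ and $j>0$, then
$$f(\eta/b^j)=\bigl(bf(\eta)-j\,a(-1)\eta\bigr)/b^{j+1}$$
has a pole of order exactly $j+1$. So $f$ is injective on
$C\otimes(W[b^{-1}]/W)$, and any element killed by a power of $f$ lies in
$V/\fn V$. Conversely $f$ is nilpotent on $\cP_v$, because it lowers the
degree.\qed

\noindent{\bf Proof of Theorem (5).} We compute the action of $f$ on
$\cZ(\tV)=\cN$. For $x\in V(\Lambda)$ we have
$$f(b)=a(-1),\qquad f(y_m)=\frac{a(-m-1)-y_ma(-1)}b,\qquad
f(x)=-\sum_{k\geq1}\frac{\alpha(-k)\,a(k)x}k.$$
For $x'\in V(\Lambda)$ and $k\ge1$ we have
$$L_{-k-1}x'=\ell_{-k-1}x'+\sum_{i=1}^k\alpha(-i)\beta(i-k-1)x'.$$
By (III.1) this gives $\pi(\alpha(-k)x')=-\ell_{-k-1}x'$. If $x$ has level $d$,
then $(n-d)x=(1-\ell_0)x$. Applying $f$ to (III.3) and using (III.1) again, we
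find $\pi(f\widetilde x)=Jx$, where
$$J=a(-1)(1-\ell_0)-\sum_{k\ge2}\frac{a(-k)\,\ell_{k-1}}k
+\sum_{k\ge1}\frac{\ell_{-k-1}\,a(k)}k.$$
By (III.2), $J$ descends to $\cN$, where it raises the level by one. Its adjoint
is $-\mathsf f$, so $\mathsf f$ maps $\DD^{d+1}$ to $\DD^d$.

By (III.1), the subspace $\pi(\cP_v)$ is graded and lies in levels at most $2n$.
It is stable under $J$, and by (III.4) it contains every element killed by a
power of $J$. So its part of level $d$ is the kernel of $J^{2n+1-d}$ on the level
$d$ part of $\cN$. Taking annihilators, we get
$\ker\theta\cap\DD^d=\mathsf f^{\,2n+1-d}\,\DD^{2n+1}$.\qed

\head{IV. Appendix.}
Here we prove Propositions (I.1.3) and (I.1.4), together with the lemmas quoted
in Section~III. The proof of (I.1.3) is a variant of the argument in [GT]. Let
$\fn_+$ be the span of the $L_m$, $m>0$. It is generated by $L_1$ and $L_2$.

\begin{stmt}{(IV.1) Lemma.}
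Let $\fn_+$ act by derivations on $Y=\QQ[y_1,y_2,\dots]$, where $y_k$ has level
$k$. Assume that $L_m$ lowers the level by $m$ and that $L_my_m\ne0$. Let $W$ be
a graded $\fn_+$-module with non-negative levels. Then setting $y=0$ gives an
isomorphism $(W\otimes Y)^{\fn_+}\to W$.
\end{stmt}

\pf If $y_m$ is the last variable occurring in $\eta\in Y$, then
$L_m\eta=(L_my_m)\,\partial\eta/\partial y_m\ne0$. So the invariants of $Y$ are
the constants. Consider the map from $Y$ to the graded dual of $U(\fn_+)$ which
sends $\eta$ to $u\mapsto(u\eta)(0)$. Its kernel is a graded submodule
containing no non-zero constant. A non-zero element of lowest level in the
kernel would be invariant, so the kernel is zero. By counting dimensions the map
is an isomorphism. Hence
$(W\otimes Y)^{\fn_+}=\mathrm{Hom}_{\fn_+}(U(\fn_+),W)=W$.\qed

\begin{stmt}{(IV.2) Lemma.}
\begin{enumerate}
\item Let $E\subset\hL_\QQ$ be a non-degenerate subspace containing the momentum
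$v$, and let $\fn$ act on $V(E)$ by the Virasoro operators of $E$. If
$\omega'\in E$ is isotropic and $(\omega',v)=1$, then
$U(\fn)\otimes V(E\cap\omega'^\perp)\to V(E)$ is bijective.
\item Let $\fn'\subset\fn$ be the ideal spanned by the $L_{-m}$, $m\ge2$. Then
$U(\fn')\otimes\tV'\to\tV$ is bijective.
\end{enumerate}
\end{stmt}

\pf Choose an isotropic $\eps'\in E$ with $(\eps',\omega')=1$. Then $V(E)$ is the
polynomial ring over $V(E\cap\omega'^\perp)$ in the $\eps'(-k)$. Filter it by the
number of these factors. The leading part of $L_{-m}$ is multiplication by
$\sum_{k=1}^m\omega'(k-m)\eps'(-k)$. These linear forms are related to the
variables by a triangular matrix with diagonal entries $\omega'(0)=1$. Item~(1)
follows from the Poincar\'e--Birkhoff--Witt theorem.

For Item~(2), filter $\tV$ by the number of factors $\alpha(-k)$. The leading
part of $L_{-m-1}$ is multiplication by $\sum_{k=1}^m\beta(k-m-1)\alpha(-k)$.
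The diagonal entries are now equal to the unit $b$, and the same argument
applies.\qed

\begin{stmt}{(IV.3) Lemma.}
Let $W$ be $V$ or $\tV$. The operators $L_1$ and $L_2+\frac32L_1^2$ map the part
of $\fn W$ where $L_0=1$ into $\fn W$.
\end{stmt}

\pf That part is spanned by elements $L_{-1}x$ and $L_{-2}y$, with $L_0x=0$ and
$L_0y=-y$. Modulo $\fn W$ the Virasoro relations give
\begin{align*}
L_1L_{-1}x&\equiv0, & L_2L_{-1}x&\equiv3L_1x, & L_1^2L_{-1}x&\equiv-2L_1x,\\
L_1L_{-2}y&\equiv0, & L_2L_{-2}y&\equiv(4L_0+13)y=9y, & L_1^2L_{-2}y&\equiv-6y.
\end{align*}
The lemma follows.\qed

\noindent{\bf Proof of Proposition (I.1.3).} Put $V':=V(N\oplus\QQ\omega)$. For
$m>0$, $L_m$ acts on $V'$ as the Virasoro operator of $N$ plus a derivation in
the $\omega(-k)$, and this derivation sends $\omega(-m)$ to $m$. By (IV.1), taking
the transverse part is bijective. It is an isometry because $\omega(-k)V'$ is
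orthogonal to $V'$. In particular the form is non-degenerate on $T_n$.

By (IV.2) we have $V=V'\oplus\fn V$. Since $V'$ is stable under $\fn_+$,
Lemma~(IV.3) gives $\cZ(V)=T_n$. The natural map $P_{v_n}\to\cZ(V)=T_n$ is then
a retraction. Its kernel $P_{v_n}\cap\fn V$ lies in the radical, and so it is
equal to the radical.\qed

\noindent{\bf (IV.4) Remark.} The proof shows that $\cP_{v_n}=\cZ(V)$. Applying
an isometry of $\Lambda$ gives the same equality for $v$.

\medskip
\noindent{\bf Proof of Proposition (I.1.4).} Let $R\subset V$ be the subring
generated by the $h_k(x)$, $x\in\hL$, so that $V_K=B_{v/2}R$. The adjoint of
multiplication by $E_x(y)$ is $E^+_x(y):=\exp\sum_{k>0}x(k)y^k/k$. This is the
ring homomorphism
$$E_{x'}(z)\mapsto(1-yz)^{-(x,x')}E_{x'}(z).$$
For $x\in\hL$ its coefficients preserve $R$. Hence the form is integral on $R$,
and so on $V_K$.

Regard the $\alpha(-k)$, and also the $\beta(-k)$, as power sums. Since
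$E_{x+x'}=E_xE_{x'}$, a basis of $R$ is given by the products
$m_\lambda(\alpha)\,\eta\,h_\mu(\beta)$. Here $m_\lambda$ and $h_\mu$ are the
monomial and complete symmetric functions, and $\eta$ runs through a homogeneous
basis of the ring generated by the $h_k(\gamma)$, $\gamma\in\Lambda$. If
$\lambda$ has $j_k$ parts equal to $k$, the component of lowest degree of this
product is
$$\prod_k\frac{\alpha(-k)^{j_k}}{j_k!}\cdot\eta\cdot
\prod_i\frac{\beta(-\mu_i)}{\mu_i}.$$
These elements form a basis of $V_\ZZ$. The operator $B_{v/2}=e^{G_1(v)/2}$ does
not change components of lowest degree, so Item~(2) follows. In level $l$ the
form pairs degree $k$ only with degree $2l-k$. So the product of two basis
elements of $V_\ZZ$ of complementary degrees equals the product of their lifts
to $R$. This completes the proof of Item~(1).

We turn to Item~(3); compare [Bo, \S3]. The operators $B_{v/2}$ and $B_{-w}$
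commute with the $G(j,\gamma)$, the operator $B_{-w}$ preserves $R$, and
$G^w(j,\gamma)=B_{-w}^jG(j,\gamma)$. So it suffices to show that the
coefficients of $\exp X$ preserve $R$, where
$$X:=\sum_{j>0}G(j,\gamma)\frac{t^j}j
=-\Res_z\,\gamma(z)\log\bigl(1-te^{\phi(z)}\bigr).$$
We have $e^{\phi(z)}=E_{-\beta}(z)E^+_\beta(z^{-1})$. Fix $l$, and restrict to
the span of the monomials in which the $\alpha(-k)$ contribute at most $l$ to the
level. This subspace is stable under all the $\gamma(k)$ and $\beta(k)$, and
$E_\beta^+$ is a polynomial on it. So $e^{\phi(z)}\in C((z))$, where $C$ is the
commutative ring generated by the coefficients of $E_{-\beta}$ and $E^+_\beta$.
The ring $C$ preserves $R$ and commutes with the $\gamma(k)$.

By induction on the power of $t$ we can factor $1-te^{\phi(z)}=g_-g_0g_+$, with
$$g_-\in1+tz^{-1}C[z^{-1}][[t]],\qquad g_0\in1+tC[[t]],\qquad
g_+\in1+tzC[[z,t]].$$
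Write $-\log g_\pm=\sum_{k>0}p_{\pm k}z^{\pm k}/k$. Then
$$X=-(\gamma,v)\log g_0+\sum_{k>0}\frac{\gamma(-k)p_{-k}+\gamma(k)p_k}k.$$
Since $[\gamma(k),\gamma(-k)]=k(\gamma,\gamma)$, we obtain
$$\exp X=g_0^{-(\gamma,v)}
\Bigl(\exp\sum_k\frac{p_kp_{-k}}k\Bigr)^{(\gamma,\gamma)/2}
\exp\Bigl(\sum_k\frac{\gamma(-k)p_{-k}}k\Bigr)
\exp\Bigl(\sum_k\frac{\gamma(k)p_k}k\Bigr).$$
On a given vector, and modulo a given power of $t$, all these sums are finite.

By Cauchy's identity, the coefficients of $\exp\sum a_kb_kz^k/k$ are integral
polynomials in those of $\exp\sum a_kz^k/k$ and $\exp\sum b_kz^k/k$. Apply this
to the pairs $(g_+^{-1},g_-^{-1})$, $(E_\gamma,g_-^{-1})$ and
$(E_\gamma^+,g_+^{-1})$. It shows that the first exponential lies in
$1+tC[[t]]$, and that the coefficients of the other two preserve $R$. Finally
$(\gamma,\gamma)/2$ is an integer, because $\Lambda$ is even. Hence the
coefficients of $\exp X$ preserve $R$.\qed

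\begin{center}{\bf References.}\end{center}
{\small
\begin{itemize}
\item[{[AH]}] M.~Atiyah, F.~Hirzebruch. {\it Vector bundles and homogeneous
spaces}, Proc. Sympos. Pure Math. 3 (1961), 7--38.
\item[{[Be]}] T.~Beckmann. {\it Derived categories of hyper-K\"ahler manifolds:
extended Mukai vector and integral structure}, Compos. Math. 159 (2023),
109--152.
\item[{[Bo]}] R.~Borcherds. {\it The fake monster formal group}, Duke Math. J.
100 (1999), 139--165.
\item[{[EGL]}] G.~Ellingsrud, L.~G\"ottsche, M.~Lehn. {\it On the cobordism
class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001),
81--100.
\item[{[GHS]}] V.~Gritsenko, K.~Hulek, G.~Sankaran. {\it Abelianisation of
orthogonal groups and the fundamental group of modular varieties}, J. Algebra
322 (2009), 463--478.
\item[{[Gr]}] I.~Grojnowski. {\it Instantons and affine algebras I}, Math. Res.
Lett. 3 (1996), 275--291.
\item[{[GT]}] P.~Goddard, C.~Thorn. {\it Compatibility of the dual Pomeron with
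unitarity and the absence of ghosts in the dual resonance model}, Phys. Lett. B
40 (1972), 235--238.
\item[{[HM]}] J.~Harvey, G.~Moore. {\it On the algebras of BPS states}, Comm.
Math. Phys. 197 (1998), 489--519.
\item[{[K]}] V.~Kac. {\it Vertex algebras for beginners}, 2nd ed., Amer. Math.
Soc., 1998.
\item[{[L]}] M.~Lehn. {\it Chern classes of tautological sheaves on Hilbert
schemes of points on surfaces}, Invent. Math. 136 (1999), 157--207.
\item[{[LL]}] E.~Looijenga, V.~Lunts. {\it A Lie algebra attached to a
projective variety}, Invent. Math. 129 (1997), 361--412.
\item[{[LQ]}] W.-P.~Li, Z.~Qin. {\it Integral cohomology of Hilbert schemes of
points on surfaces}, Comm. Anal. Geom. 16 (2008), 969--988.
\item[{[LQW]}] W.-P.~Li, Z.~Qin, W.~Wang. {\it Hilbert schemes and $W$
algebras}, Int. Math. Res. Not. (2002), 1427--1456.
\item[{[Ma1]}] E.~Markman. {\it Integral generators for the cohomology ring of
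moduli spaces of sheaves over Poisson surfaces}, Adv. Math. 208 (2007),
622--646.
\item[{[Ma2]}] E.~Markman. {\it On the monodromy of moduli spaces of sheaves on
K3 surfaces}, J. Algebraic Geom. 17 (2008), 29--99.
\item[{[Ma3]}] E.~Markman. {\it Integral constraints on the monodromy group of
the hyperk\"ahler resolution of a symmetric product of a K3 surface}, Internat.
J. Math. 21 (2010), 169--223.
\item[{[MSY]}] D.~Maulik, J.~Shen, Q.~Yin. {\it On the Orlov conjecture for
hyper-K\"ahler varieties via hyperholomorphic bundles}, arXiv:2601.20289.
\item[{[N]}] H.~Nakajima. {\it Heisenberg algebra and Hilbert schemes of points
on projective surfaces}, Ann. of Math. 145 (1997), 379--388.
\item[{[O]}] K.~O'Grady. {\it The weight-two Hodge structure of moduli spaces of
sheaves on a K3 surface}, J. Algebraic Geom. 6 (1997), 599--644.
\item[{[Ob1]}] G.~Oberdieck. {\it A Lie algebra action on the Chow ring of the
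Hilbert scheme of points of a K3 surface}, Comment. Math. Helv. 96 (2021),
65--77.
\item[{[Ob2]}] G.~Oberdieck. {\it Universality of descendent integrals over
moduli spaces of stable sheaves on K3 surfaces}, SIGMA 18 (2022), 076.
\item[{[P]}] A.~Polishchuk. {\it Universal algebraic equivalences between
tautological cycles on Jacobians of curves}, Math. Z. 251 (2005), 875--897.
\item[{[PR]}] A.~Perego, A.~Rapagnetta. {\it The second integral cohomology of
moduli spaces of sheaves on K3 and Abelian surfaces}, arXiv:2012.10649.
\item[{[W]}] Weisheng Wang. {\it Virasoro constraints for K3 surfaces and
monodromy operators}, arXiv:2404.12723.
\item[{[QW]}] Z.~Qin, W.~Wang. {\it Integral operators and integral cohomology
classes of Hilbert schemes}, Math. Ann. 331 (2005), 669--692.
\item[{[Y]}] K.~Yoshioka. {\it Moduli spaces of stable sheaves on abelian
surfaces}, Math. Ann. 321 (2001), 817--884.
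\end{itemize}}

\end{document}
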